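# The sharp decay threshold for reducibility of the quasi-periodically forced quantum harmonic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly how fast a bounded, time quasi-periodic potential with $n$ frequencies must decay to guarantee that the perturbed harmonic oscillator on $\mathbb R^d$ is reducible for most frequencies. The criterion is the convergence of an integral. The threshold is $(\ln|x|)^{-n}$ for every $d\ge2$, and $(\ln\ln|x|)^{-n}$ for $d=1$. Whenever the integral diverges, we construct a smooth potential for which no norm-continuous reduction exists, for almost every frequency and every positive coupling. In particular, Eliasson's question on bounded potentials has a negative answer for such reductions.

## 1. Introduction

Let $H_0=-\Delta+|x|^2$ on $L^2(\mathbb R^d)$. Let $\mathcal H^p$ be the domain of $H_0^{p/2}$ for $p\ge 0$, and let $\mathcal H^{-p}$ be its dual. We study
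$$i\partial_tu=H_0u+\epsilon V(x,\omega t)u,\qquad \omega\in\Omega=[0,2\pi)^n.\tag{1.1}$$

Put $\mathbb T^n_\sigma=\{\varphi\in\mathbb C^n/2\pi\mathbb Z^n:\max_i|\operatorname{Im}\varphi_i|<\sigma\}$. For a nonincreasing $\rho:[0,\infty)\to(0,1]$, let $\mathcal V(\rho,\sigma)$ be the set of potentials that are measurable in $x$, holomorphic in $\varphi\in\mathbb T^n_\sigma$, real for real $\varphi$, and satisfy
$$|V(x,\varphi)|\le\rho(|x|)\quad\text{on }\mathbb R^d\times\mathbb T^n_\sigma .$$

Let $\mathcal U(t;\varphi)$ be the propagator of $H_0+\epsilon V(x,\varphi+\omega t)$ from time $0$ to time $t$. We call (1.1) *reducible* if
$$\mathcal U(t;0)=U(\omega t)\,\mathcal G_t\,U(0)^{-1}\tag{1.2}$$
for a one-parameter group $\mathcal G_t$ and a norm-continuous map $U:\mathbb T^n\to GL(L^2)$.

### Known results

For $d=1$, W.-M. Wang [W] proved that the Floquet spectrum is pure point for an exponentially decaying potential. Grébert and Thomann [GT] proved reducibility under polynomial decay. Wang and Liang [WL] allowed the decay $(\ln|x|)^{-4(n+2)}$, with bounds on derivatives. Grébert and Paturel [GP] treated decaying potentials in every dimension.

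The best result we know that assumes only decay is due to Liang and Wang [LW1]. They take
$$\rho(R)=(1+\ln(1+R^2))^{-2\iota}\tag{1.3}$$
with $\iota\ge(n+d+1)/2$. They prove reducibility outside a set of frequencies of measure $O(\epsilon^{1/6})$, with $U-I=O(\epsilon^{5/12})$ on $\mathcal H^p$ for $0\le p\le1$.

In 2011 Eliasson asked whether, for $d=1$, it suffices that the smooth potential be bounded (see [WL, HW]). Haus and Wang [HW], improving [LW2], proved reducibility for bounded $V$ with $|\partial_xV|\le C(1+|x|)^\delta$ and $\delta<1$. They record Eliasson's question as open.

### New results

Define
$$\Lambda_d(t)=\begin{cases}e^t,&d\ge2,\\ \exp(e^t),&d=1,\end{cases}\qquad J(\rho)=\int_0^\infty\rho(\Lambda_d(t))\,t^{n-1}\,dt .$$
For any $c>0$, monotonicity shows that $J(\rho)<\infty$ if and only if $\sum_{K\ge1}K^{n-1}\rho(\Lambda_d(cK))<\infty$.

**Theorem 1.** Suppose $J(\rho)<\infty$ and $0<\sigma'<\sigma$. There are $c,C>0$, depending only on $n,d,\rho,\sigma,\sigma'$, with the following property. Let $V\in\mathcal V(\rho,\sigma)$, $0<\gamma\le1$ and $0<\epsilon\le c\gamma$. For all $\omega\in\Omega$ outside a set of measure at most $C\gamma$, there exist

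- a self-adjoint operator $W$ commuting with $H_0$, with $\|W\|\le C\epsilon$, and
- a holomorphic map $U$ on $\mathbb T^n_{\sigma'}$, unitary on $L^2$ for real $\varphi$, with
$$\|U(\varphi)^{\pm1}-I\|_{\mathcal B(\mathcal H^p)}\le C\epsilon/\gamma\qquad(|p|\le2),$$

such that $u=U(\omega t)v$ transforms (1.1) into $i\partial_tv=(H_0+W)v$.

For these $\omega$, solutions in $\mathcal H^p$, $|p|\le2$, are therefore bounded and almost periodic, and the Floquet operator has pure point spectrum.

**Theorem 2.** Suppose $J(\rho)=\infty$ and $\sigma>0$. There are a $C^\infty$ potential $V\in\mathcal V(\rho,\sigma)$ and a set $\Omega_*\subset\Omega$ of full measure such that (1.1) is not reducible for any $\omega\in\Omega_*$ and any $\epsilon>0$. If $d\ge2$, $V$ is radial. If $d=1$, then $|\partial_xV|\le C|x|\rho(|x|)$.

These theorems have the following consequences.

1. For (1.3) and $d\ge2$, the condition $\iota\ge(n+d+1)/2$ is replaced by $\iota>n/2$, and the result is false at $\iota=n/2$.
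2. For $d=1$ every $\iota>0$ suffices. Decay like $(\ln\ln|x|)^{-\delta}$ suffices if and only if $\delta>n$.
3. Taking $\gamma=\epsilon/c$, the excluded set has measure $O(\epsilon)$. Taking $\gamma=\epsilon^{7/12}$ gives the bound $\epsilon^{5/12}$ of [LW1], with excluded measure $O(\epsilon^{7/12})$.
4. The case $d=1$, $\rho\equiv1$ answers Eliasson's question negatively, for reducibility in the sense (1.2). It also shows that the theorem of [HW] fails at $\delta=1$.

Definition (1.2) asks for less than the reducibility theorems above provide: $U$ need not be analytic, unitary or close to $I$. Some such regularity is needed in Theorem 2, since for $n=1$ Floquet theory always gives a strongly continuous $U$. Theorem 2 makes no claim about the spectral type of the Floquet operator.

### Method and credits

To prove Theorem 1, we first remove, by a single contraction, all couplings with time frequency $k$ except those among $O(e^{\eta|k|})$ modes. Analyticity in time makes the remainder smoothing, and a KAM scheme then removes it. For $d=1$ we also show that a bounded potential is nearly a Toeplitz matrix at most energies. To prove Theorem 2, we place many two-level Rabi resonators in disjoint shells.

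Several ingredients come from earlier work:

- weighted block norms from [GT, GP, LW1];
- elimination of nonresonant terms by a fixed point, as in Hou and You [HY];
- regularization followed by Melnikov conditions that lose derivatives, as in [BBHM, BLM];
- the difference matrix and its computation by ladder operators from [LW2, HW], and the passage from $L^2$ to $\mathcal H^{\pm2}$ from [HW].

## 2. Tools

Constants never depend on $\epsilon,\gamma,\omega$. We write $\mathbb N=\{0,1,\dots\}$, $|k|=\sum|k_i|$ and $\langle k\rangle=1+|k|$. For frequencies and angles we use the maximum norm. For a function of $\omega$ with values in a normed space, set
$$\|f\|^\gamma=\sup\|f\|+\gamma\operatorname{Lip}f.$$
For $k\ne0$ and $x\in\mathbb R$ we have the elementary bounds
$$\big|\{\omega\in\Omega:|k\cdot\omega-x|<\delta\}\big|\le \frac{C\delta}{|k|},\qquad \big|\{\omega\in\Omega:\operatorname{dist}(k\cdot\omega,2\mathbb Z)<\delta\}\big|\le C\delta.\tag{2.1}$$

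### 2.1 Quoted facts

Let $h_a$, $a\in\mathbb N$, be the normalized Hermite functions on $\mathbb R$.

**(F1)** [Sz, §8.91] $\|h_a\|_\infty\le C(1+a)^{-1/12}$.

**(F2)** (Plancherel–Rotach, [Sz, Theorem 8.22.9].) Uniformly for $a\ge1$ and $|x|\le\sqrt a$,
$$h_a(x)=\sqrt{2/\pi}\,(2a+1-x^2)^{-1/4}\big(\cos\theta_a(x)+O(1/a)\big),$$
where $\theta_a(x)=\int_0^x\sqrt{2a+1-y^2}\,dy-a\pi/2$.

**(F3)** [F, §1.9] For $j\ge0$,
$$\int e^{i\xi x}h_ah_{a+j}\,dx=\sqrt{\tfrac{a!}{(a+j)!}}\,\Big(\tfrac{i\xi}{\sqrt2}\Big)^je^{-\xi^2/4}L_a^{(j)}(\xi^2/2).$$
By Laguerre orthogonality, for fixed $j$ these functions of $\xi$ are orthogonal in $L^2(\mathbb R,|\xi|d\xi)$, with squared norm $2$.

**(F4)** [BDM] If the spectra of Hermitian matrices $A,B$ are at distance at least $\delta$, the inverse of $X\mapsto AX-XB$ has norm at most $C/\delta$ for the operator norm. The constant $C$ is absolute.

**(F5)** (Khintchine–Groshev, [Sp, Chapter 1].) If $\psi>0$ is nonincreasing and $\sum K^{n-1}\psi(K)=\infty$, then for almost every $\omega\in\mathbb R^n$ there are infinitely many $k\in\mathbb Z^n$ with $\operatorname{dist}(k\cdot\omega,\mathbb Z)<\psi(|k|)$.

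### 2.2 Conjugations

Let $\Pi_a$ be the spectral projection of $H_0$ for the eigenvalue $2a+d$. Its rank $m_a=\binom{a+d-1}{d-1}$ satisfies
$$m_b\le m_a(1+|a-b|)^{d-1}.$$
For $A(\varphi)=\sum_k\hat A(k)e^{ik\cdot\varphi}$, put $A_{ab}(k)=\Pi_a\hat A(k)\Pi_b$ and $\operatorname{diag}A=\sum_aA_{aa}(0)$. Let $\mathcal A_s$ be the Banach algebra with norm
$$\|A\|_s=\sum_ke^{s|k|}\|\hat A(k)\|.$$
Self-adjointness and unitarity always refer to real $\varphi$. A *normal form* is a bounded self-adjoint $Z$ with $Z=\operatorname{diag}Z$.

Define $\mathcal LA=-i\omega\cdot\partial_\varphi A+[H_0,A]$ blockwise:
$$(\mathcal LA)_{ab}(k)=(k\cdot\omega+2(a-b))A_{ab}(k).$$
If $A,\mathcal LA\in\mathcal A_s$, then $[H_0,A(\varphi)]$ is bounded and $A(\varphi)$ preserves $\mathcal H^2$. So $\mathcal L$ obeys the Leibniz rule on such elements.

We say that an invertible $U$ *conjugates $Q$ to $P$* if $\mathcal LU+QU=UP$. Then $u=U(\omega t)v$ transforms the equation with Hamiltonian $H_0+Q(\omega t)$ into the one with $H_0+P(\omega t)$. Conjugations compose. The relation passes to limits in $\mathcal A_s$, because it can be checked blockwise.

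For a normal form $Z$ put $\mathcal L_Z=\mathcal L+[Z,\cdot]$. If $S$ and $Y=\mathcal L_ZS$ lie in $\mathcal A_s$, then $e^{-S}\mathcal L_Ze^S=\int_0^1e^{-tS}Ye^{tS}dt$. Hence
$$e^S\ \text{ conjugates }\ Z+Q\ \text{ to }\ Z+Q+Y+\mathcal N(S,Q,Y),\tag{2.2}$$
where
$$\mathcal N(S,Q,Y)=\sum_{m\ge1}\frac{(-\operatorname{ad}S)^m}{m!}\Big(Q+\frac Y{m+1}\Big).$$
Suppose $\operatorname{ad}S$ and $\operatorname{ad}S'$ have norm at most $\alpha\le1$ on a Banach space with norm $|\cdot|$. Writing $\mathcal N'=\mathcal N(S',Q',Y')$ and telescoping, we get
$$\begin{aligned}|\mathcal N|&\le2\alpha(|Q|+|Y|),\\ |\mathcal N-\mathcal N'|&\le2\alpha(|Q-Q'|+|Y-Y'|)+3\|\operatorname{ad}(S-S')\|(|Q'|+|Y'|).\end{aligned}\tag{2.3}$$

**Lemma 3.** Let $(X,|\cdot|)$ be a Banach space continuously embedded in $\mathcal A_s$. Let $\chi:X\to X$ and $\Gamma:X\to\mathcal A_s$ be bounded linear maps with
$$\mathcal L_Z\Gamma=-\chi,\qquad |[\Gamma F,A]|\le\beta|F||A|.$$
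Suppose $|Q|\le\epsilon$ and $\beta\epsilon$ is small in terms of $\|\chi\|$. Then
$$\Phi_Q(F)=Q+\mathcal N(\Gamma F,Q,-\chi F)$$
is a contraction of the ball $|F|\le2\epsilon$. Its fixed point $F$ is a $4$-Lipschitz function of $Q$, and $e^{\Gamma F}$ conjugates $Z+Q$ to $Z+(1-\chi)F$.

*Proof.* By (2.3), $\Phi_Q$ preserves the ball, and $|\Phi_Q(F)-\Phi_{Q'}(F')|\le2|Q-Q'|+\frac12|F-F'|$. The last claim is (2.2) with $Y=-\chi F$. ∎

In our applications with real $\omega$, $\chi$ preserves self-adjointness and $\Gamma$ maps self-adjoint elements to skew-adjoint ones. So for self-adjoint $Q$, the fixed point is self-adjoint and $e^{\Gamma F}$ is unitary.

### 2.3 Weighted norms

For a weight $r=(r_a)$ with $0<r_a\le1$, not necessarily monotone, put
$$|A|_r=\max\Big\{\|A\|,\ \sup_{a,b}\frac{\|A_{ab}\|}{\sqrt{r_ar_b}}\Big\},$$
$$[\![S]\!]_r=\max\Big\{\sup_a\sum_b\|S_{ab}\|\sqrt{\tfrac{r_b}{r_a}},\ \sup_b\sum_a\|S_{ab}\|\sqrt{\tfrac{r_a}{r_b}}\Big\}.$$
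Define $|A|_{r,s}=\sum_ke^{s|k|}|\hat A(k)|_r$, and similarly $[\![S]\!]_{r,s}$. Schur's test and block multiplication give
$$\|S\|_s\le[\![S]\!]_{r,s},\qquad|[S,A]|_{r,s}\le2[\![S]\!]_{r,s}|A|_{r,s}.\tag{2.4}$$
Moreover, if $\|S_{ab}\|\le t_{ab}\|A_{ab}\|$ for all $a,b$, then
$$[\![S]\!]_r\le|A|_r\max\Big\{\sup_a\sum_bt_{ab}r_b,\ \sup_b\sum_at_{ab}r_a\Big\}.\tag{2.5}$$

## 3. An abstract reducibility result

**Proposition 4.** Let $0<s'<s$, $\eta=(s-s')/8$, $B\ge1$ and $0<\gamma\le1$. On a Borel set $\mathcal D\subset\Omega$, let $Z=\sum_az_a(\omega)\Pi_a$ with $z_a$ real, and let $Q(\omega)$ be self-adjoint, with
$$\|Z\|^\gamma+|Q|^\gamma_{r,s}\le\epsilon .$$
Suppose there are sets $E_K\subset\mathbb N$ and nonincreasing numbers $\psi_K\ge K^{-n-1}$, $K\ge1$, such that:

- **(a)** $\sum_KK^{n-1}\psi_K\le B$ and $\sum_{a\in E_K}m_a\le Be^{\eta K}$;
- **(b)** if $|a-b|\le4K$ and $\{a,b\}\not\subset E_K$, then $r_a,r_b\le\psi_K$ and $|z_a-z_b|\le\epsilon\psi_K$ on $\mathcal D$.

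If $\epsilon\le c\gamma$, then for $\omega\in\mathcal D$ outside a set of measure at most $C\gamma$, a unitary $U$ conjugates $Z+Q$ to a normal form $W$, with
$$\|U-I\|_{s'}\le C\epsilon/\gamma,\qquad\|W\|\le C\epsilon.$$
The constants depend only on $n,d,s,s',B$.

*Proof.* Let $\kappa(a)=\min\{K:a\in E_K\}$. It is finite by (b), since $r_a>0$ and $\psi_K\to0$. Again by (b),
$$r_b\le\mathbf 1_{\kappa(b)=1}+\sum_{K\ge1}(\psi_K-\psi_{K+1})\mathbf 1_{\kappa(b)\le K+1}.$$
The set $\{\kappa\le K+1\}$ has at most $Ce^{\eta K}$ elements. So the sum of $(1+|b-x|)^{-1}$ over it is at most $CK$, for every real $x$. Summing by parts,
$$\sup_{x\in\mathbb R}\sum_b\frac{r_b}{1+|b-x|}\le C+C\sum_K\psi_K\le C.\tag{3.1}$$

**Step 1: regularization.** Let
$$\mathcal D_0=\{\omega\in\mathcal D:\operatorname{dist}(k\cdot\omega,2\mathbb Z)\ge\gamma\psi_{|k|}\text{ for all }k\ne0\}.$$
By (2.1) and (a), $|\mathcal D\setminus\mathcal D_0|\le C\gamma$.

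Call $(k,a,b)$ *resonant* if either $k=0$ and $a=b$, or $k\ne0$ and $a,b\in E_{|k|}$. Let $\mathcal R$ keep only the resonant blocks. On each Fourier coefficient it is a compression or the block-diagonal projection, so it does not increase $|\cdot|_{r,s}$. Put $\chi=1-\mathcal R$. On nonresonant triples put
$$D^0=k\cdot\omega+2(a-b),\qquad D=D^0+z_a-z_b,\qquad(\Gamma F)_{ab}(k)=-F_{ab}(k)/D,$$
and let the other blocks of $\Gamma F$ vanish. Then $\mathcal L_Z\Gamma=-\chi$.

Take $\omega\in\mathcal D_0$ and a nonresonant triple. If $|D^0|\ge1$, then $|D|\ge|D^0|/2$. If $|D^0|<1$, then $k\neq0$ and $|a-b|\le4|k|$, so (b) gives
$$|D|\ge(\gamma-\epsilon)\psi_{|k|}\ge\tfrac\gamma2\max\{r_a,r_b,|k|^{-n-1}\}.$$
For fixed $(k,a)$ the second case occurs for at most one $b$, and symmetrically in $a,b$. By (2.5) and (3.1), for every width $t\le s$,
$$[\![\Gamma F]\!]_{r,t}\le C\gamma^{-1}|F|_{r,t}.$$
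Lemma 3 therefore gives $F$ with $|F|_{r,s}\le2\epsilon$ such that $e^{\Gamma F}$ conjugates $Z+Q$ to $Z+\mathcal RF$.

For $\omega,\omega'\in\mathcal D_0$ we have $|D(\omega)-D(\omega')|\le\langle k\rangle|\omega-\omega'|$. Hence
$$|D(\omega)^{-1}-D(\omega')^{-1}|\le2\gamma^{-1}\langle k\rangle^{n+2}|\omega-\omega'|\,|D(\omega)|^{-1},$$
and so
$$[\![(\Gamma_\omega-\Gamma_{\omega'})F_{\omega'}]\!]_{r,s-\eta}\le C\epsilon\gamma^{-2}|\omega-\omega'|.$$
Subtract the two fixed point equations and use (2.3) at width $s-\eta$:
$$|F_\omega-F_{\omega'}|\le2|Q_\omega-Q_{\omega'}|+\tfrac12|F_\omega-F_{\omega'}|+C\epsilon^2\gamma^{-2}|\omega-\omega'|.$$
Thus $|F|^\gamma_{r,s-\eta}\le C\epsilon$.

Write $Z+\mathcal RF=W_0+G_0$ with $W_0=Z+\operatorname{diag}F$, and introduce the new weight
$$q_a=e^{-6\eta\kappa(a)}.$$
On the support of $\hat G_0(k)$ we have $\sqrt{q_aq_b}\ge e^{-6\eta|k|}$. Together with (a), this yields
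$$\|W_0\|^\gamma+|G_0|^\gamma_{q,s-7\eta}\le C\epsilon,\qquad\sum_am_a^2\sqrt{q_a}\le B^2\sum_Ke^{-\eta K}\le C.\tag{3.2}$$

**Step 2: iteration.** Put $s_\nu=s'+2^{-\nu}\eta$, so that $s_0=s-7\eta$, and put $\tau=n+d+1$. Suppose that on $\mathcal D_\nu$ we have reached $W_\nu+G_\nu$, where $W_\nu$ is a normal form with $\|W_\nu\|^\gamma\le\gamma/4$. Let $\epsilon_\nu=|G_\nu|^\gamma_{q,s_\nu}$.

By Weyl's inequality, the ordered eigenvalues $\mu_{a,i}$ of $(W_\nu)_{aa}$ are $\frac14$-Lipschitz in $\omega$. Let $\mathcal D_{\nu+1}\subset\mathcal D_\nu$ be the set where
$$|k\cdot\omega+2(a-b)+\mu_{a,i}-\mu_{b,j}|\ge\gamma2^{-\nu}|k|^{-\tau}\max(q_a,q_b)^{1/2}\tag{3.3}$$
for all $k\ne0$, all $|a-b|\le4|k|$ and all $i,j$.

Along a coordinate direction in which $k$ has a nonzero component, the expression inside the absolute value has difference quotients of modulus at least $1/2$. Fubini's theorem and (3.2) give
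$$|\mathcal D_\nu\setminus\mathcal D_{\nu+1}|\le C\gamma2^{-\nu}\sum_{k\ne0}|k|^{d-\tau}\sum_am_a^2\sqrt{q_a}\le C\gamma2^{-\nu}.$$
If $|a-b|>4|k|$, which includes the case $k=0$, $a\ne b$, the left side of (3.3) is automatically at least $1$.

Let $T_{kab}$ be the inverse of $\mathcal L_{W_\nu}$ on the block $(k,a,b)\neq(0,a,a)$. By (F4) and the resolvent identity, on $\mathcal D_{\nu+1}$,
$$\|T_{kab}\|^\gamma\le\begin{cases}C4^\nu\gamma^{-1}|k|^{2\tau+1}/\max(q_a,q_b),&|a-b|\le4|k|,\\ C\langle k\rangle,&|a-b|>4|k|.\end{cases}$$
Since $\sum q_b\le C$, it follows that
$$\sum_bq_b\|T_{kab}\|^\gamma\le C4^\nu\gamma^{-1}\langle k\rangle^{2\tau+2},$$
and symmetrically in $a,b$. By (2.5), the equation $\mathcal L_{W_\nu}S_\nu=Y_\nu:=\operatorname{diag}G_\nu-G_\nu$ has a skew-adjoint solution with
$$[\![S_\nu]\!]^\gamma_{q,s_{\nu+1}}\le C^{\nu+1}\epsilon_\nu/\gamma .$$

Put $W_{\nu+1}=W_\nu+\operatorname{diag}G_\nu$ and $G_{\nu+1}=\mathcal N(S_\nu,G_\nu,Y_\nu)$. By (2.2), $e^{S_\nu}$ conjugates $W_\nu+G_\nu$ to $W_{\nu+1}+G_{\nu+1}$. As long as the bound on $S_\nu$ is at most $1/2$, (2.3) and (2.4) give
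$$\epsilon_{\nu+1}\le C_1^{\nu+1}\epsilon_\nu^2/\gamma$$
for a fixed large $C_1$.

The numbers $x_\nu=C_1^{\nu+2}\epsilon_\nu/\gamma$ thus satisfy $x_{\nu+1}\le x_\nu^2$, and $x_0\le C\epsilon/\gamma$. For small $\epsilon/\gamma$ the induction continues indefinitely, with
$$\sum_\nu\epsilon_\nu\le C\epsilon,\qquad\sum_\nu\|S_\nu\|_{s'}\le C\epsilon/\gamma.$$
On $\bigcap_\nu\mathcal D_\nu$ take $U=e^{\Gamma F}e^{S_0}e^{S_1}\cdots$ and $W=\lim W_\nu$. ∎

## 4. Proof of Theorem 1 for $d\ge2$

We first show that
$$\|\mathbf 1_{|x|\le R}\Pi_a\|^2\le CR(1+a)^{-1/6}.\tag{4.1}$$
Expand $u\in\operatorname{Ran}\Pi_a$ in the products $h_{\alpha_1}\otimes\dots\otimes h_{\alpha_d}$ with $|\alpha|=a$. Split it orthogonally as $u_1+\dots+u_d$, where $u_i$ contains only terms with $\alpha_i\ge a/d$. Two distinct multi-indices of the same length differ in some coordinate other than $i$. So the terms of $u_i$ remain orthogonal on the slab $|x_i|\le R$. By (F1),
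$$\|\mathbf 1_{|x_i|\le R}u_i\|^2\le CR(1+a)^{-1/6}\|u_i\|^2,$$
which proves (4.1).

Put $R_a=(1+a)^{1/12}$ and $r_a=\max\{\rho(R_a),R_a^{-1}\}$. By (4.1), $\|\rho(|x|)^{1/2}\Pi_a\|^2\le Cr_a$. Since $|\hat V(x,k)|\le\rho(|x|)e^{-\sigma|k|}$, we obtain
$$\|V_{ab}(k)\|\le Ce^{-\sigma|k|}\sqrt{r_ar_b}.$$
Fix $\sigma'<s'<s<\sigma$. Then $|V|_{r,s}\le C$. Take $Z=0$ and
$$E_K=\{a:a\le e^{\eta K/d}+4K\},\qquad\psi_K=\rho(e^{\eta K/(12d)})+e^{-\eta K/(12d)}+K^{-n-1}.$$
Condition (a) holds because $J(\rho)<\infty$ and $m_a\le(1+a)^{d-1}$. Under the hypothesis of (b), both $a$ and $b$ exceed $e^{\eta K/d}$, so (b) holds too. Proposition 4, with $C\epsilon$ in place of $\epsilon$, gives $U$ and $W$.

**Sobolev bounds (any $d$).** The conjugation identity reads
$$[H_0,U-I]=i\omega\cdot\partial_\varphi U+UW-\epsilon VU .$$
On $\mathbb T^n_{\sigma'}$ the right side has norm at most $C\epsilon/\gamma$. Therefore $\|H_0^{\pm1}(U-I)H_0^{\mp1}\|\le C\epsilon/\gamma$. Interpolation gives the bound for $U-I$ on $\mathcal H^p$, $|p|\le2$. A Neumann series gives the bound for $U^{-1}-I$. ∎

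## 5. Proof of Theorem 1 for $d=1$

Identify operators with their matrices in the Hermite basis, extended by zero to $\ell^2(\mathbb Z)$. The definitions of §2.2 make sense there. Let $N$ be multiplication by the index $a$, and put
$$A^+_{ab}=A_{a+1,b+1},\qquad\Delta A=A^+-A,\qquad\|A\|_*^2=\sum_{a,b}\frac{|A_{ab}|^2}{1+(a-b)^2}.$$
Also put $\|A\|_{*,s}=\sum_ke^{s|k|}\|\hat A(k)\|_*$.

### 5.1 Bounded potentials are nearly Toeplitz

**Lemma 5.** If $|f|\le1$ and $f$ is supported in $[-R,R]$, $R\ge e$, then the matrix of multiplication by $f$ satisfies $\|\Delta f\|_*^2\le C\ln R$.

*Proof.* By (F3), Parseval's identity and Bessel's inequality, every $g\in L^2$ satisfies
$$\sup_{j\in\mathbb Z}\sum_a|g_{a,a+j}|^2\le C\int|\hat g(\xi)|^2\frac{d\xi}{|\xi|}.\tag{5.1}$$
The nonzero entries of $\Delta f$ with $a\le0$ or $b<0$ lie in two rows and one column, and contribute $O(1)$. Fix $M=2^i$, $i\ge0$, and consider the entries with $M\le a<2M$ and $b\ge0$.

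The three-term recurrence gives $\|x^Mh_a\|\le(6M)^{M/2}$ for $a\le2M$. Hence $\|\mathbf 1_{|x|>5\sqrt M}h_a\|\le2^{-M}$. So the part of $f$ in $|x|>5\sqrt M$ contributes at most $CM4^{-M}$.

Let $g=f\mathbf 1_{|x|\le5\sqrt M}$. Split $g=g_0+g_1$, with frequencies $|\xi|\le\sqrt M$ and $|\xi|>\sqrt M$ respectively. By (5.1), $g_1$ contributes at most $CM^{-1/2}\|g\|_2^2$.

For $g_0$, take the $(a,b+1)$ entry of the identity $[x+\partial_x,g_0]=g_0'$. This gives
$$(\Delta g_0)_{ab}=\frac{(g_0')_{a,b+1}}{\sqrt{2(a+1)}}+\Big(\sqrt{\tfrac{b+1}{a+1}}-1\Big)(g_0)_{ab}.$$
By (5.1), the first term contributes at most
$$CM^{-1}\int_{|\xi|\le\sqrt M}|\xi||\hat g|^2\,d\xi\le CM^{-1/2}\|g\|_2^2.$$
The bracket in the second term has modulus at most $|a-b|/M$. So that term contributes at most
$$M^{-2}\sum_{M\le a<2M}\|g_0h_a\|^2\le CM^{-1}\|g\|_2^2.$$
Finally, $M^{-1/2}\|g\|_2^2\le10\min(1,R/\sqrt M)$, whose sum over dyadic $M$ is $O(\ln R)$. ∎

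### 5.2 Removing entries far from the diagonal

Let $\tilde\Omega=\{\omega\in\mathbb C^n:|\omega|<8\}$, a neighbourhood of $\overline\Omega$.

**Lemma 6.** If $\|Q\|_s$ is small enough, there are $S(Q),P(Q)\in\mathcal A_s$, holomorphic in $\omega\in\tilde\Omega$, such that $e^{S(Q)}$ conjugates $Q$ to $P(Q)$ and, uniformly in $\omega$:

1. $P(Q)_{ab}(k)=0$ for $|a-b|>9\langle k\rangle$;
2. $\|S(Q)\|_s+\|P(Q)\|_s\le C\|Q\|_s$ and $\|P(Q)-P(Q')\|_s\le C\|Q-Q'\|_s$;
3. $\|\Delta P(Q)\|_{*,s}\le4\|\Delta Q\|_{*,s}$.

If $Q$ is supported in $\mathbb N\times\mathbb N$, so are $S(Q)$ and $P(Q)$. If $Q$ is self-adjoint and $\omega$ is real, $S(Q)$ is skew-adjoint.

*Proof.* Fix a smooth even $\zeta:\mathbb R\to[0,1]$ that vanishes on $[-8,8]$ and equals $1$ outside $[-9,9]$. Put
$$(\chi F)_{ab}(k)=\zeta\Big(\frac{a-b}{\langle k\rangle}\Big)F_{ab}(k),\qquad(\Gamma F)_{ab}(k)=-\frac{(\chi F)_{ab}(k)}{k\cdot\omega+2(a-b)}.$$

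If $\phi\in H^1(\mathbb R)$, then $\phi(y)=\int\check\phi(t)e^{ity}dt$ with $\|\check\phi\|_1\le C\|\phi\|_{H^1}$. Multiplying the entries of $A$ by $\phi((a-b)/L)$ produces $\int\check\phi(t)e^{itN/L}Ae^{-itN/L}dt$, whose norm is at most $C\|\phi\|_{H^1}\|A\|$.

Let $w=k\cdot\omega/\langle k\rangle$, so that $|w|\le8$. The three functions
$$1-\zeta(y),\qquad\frac{\zeta(y)}{w+2y},\qquad\frac{y\zeta(y)}{w+2y}-\frac12$$
are bounded in $H^1$, uniformly in $w$, and holomorphic in $w$. Hence, for each Fourier coefficient,
$$\|\chi F\|+\|\Gamma F\|+\|[N,\Gamma F]\|\le C\|F\|.\tag{5.2}$$
Apply Lemma 3 with $X=\mathcal A_s$ and $Z=0$, and set $S=\Gamma F$, $P=(1-\chi)F$. This gives every assertion except 3, since holomorphy and support pass to the limit of the Picard iterates.

To prove 3, let $A$ be bounded with $\|A\|_*<\infty$. Write $A=B+i[N,B]$, so that $\|B\|_{HS}=\|A\|_*$. For any $S$ with $S$ and $[N,S]$ bounded,
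$$SA=SB+i[N,SB]-i[N,S]B.$$
Thus $\|SA\|_*\le(\|S\|+\|[N,S]\|)\|A\|_*$, and the same holds for $AS$.

On the support of $\chi$ we have $|k\cdot\omega+2(a-b)|\ge|a-b|\ge1$. So $\|\Gamma F\|_{HS}\le C\|F\|_*$. Together with (5.2), these bounds give
$$\|[\Gamma F,A]\|_{*,s}\le C\min\{\|F\|_s\|A\|_{*,s},\ \|F\|_{*,s}\|A\|_s\}.$$
Also, neither $\chi$ nor $1-\chi$ increases $\|\cdot\|_{*,s}$.

Now telescope each term of $\mathcal N$. Measure the one difference factor in $\|\cdot\|_{*,s}$ and all other factors in $\|\cdot\|_s$. On a small ball of $\mathcal A_s$ this gives
$$\|\Phi_Q(F)-\Phi_{Q'}(F')\|_{*,s}\le2\|Q-Q'\|_{*,s}+\tfrac12\|F-F'\|_{*,s}.$$
Iterating from $F=F'=0$ and using Fatou's lemma, we get $\|P(Q)-P(Q')\|_{*,s}\le4\|Q-Q'\|_{*,s}$.

The map $A\mapsto A^+$ is an isometric automorphism commuting with $\chi$ and $\Gamma$. Therefore $P(Q^+)=P(Q)^+$, and taking $Q'=Q^+$ proves 3. ∎

### 5.3 Removing the Toeplitz part

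Fix $\sigma>s_1>s_2>s_3>s_4>s>s'>\sigma'$. For $R\ge e$, apply Lemma 6 at width $s_1$ to define
$$P=P(\epsilon V),\qquad P^R=P(\epsilon V\mathbf 1_{|x|\le R}).$$
Let
$$\mathcal D=\{\omega\in\Omega:\operatorname{dist}(k\cdot\omega,2\mathbb Z)\ge\gamma|k|^{-n-1}\text{ for all }k\ne0\}.$$
By (2.1), $|\Omega\setminus\mathcal D|\le C\gamma$. The norms $|\cdot|^\gamma$ below are taken on $\mathcal D$.

For $\ell=(k,j)\in\mathbb Z^{n+1}$, put $|\ell|=\max(|k|,|j|/9)$ and $A_\ell(a)=A_{a+j,a}(k)$. For $p=2,\infty$ define
$$\|A\|_{t,p}=\sum_\ell e^{t|\ell|}\,\big\|\big(|A_\ell(a)|^\gamma\big)_{a\in\mathbb Z}\big\|_{\ell^p}.$$
Then $\|A\|_t^\gamma\le\|A\|_{t,\infty}$. Both $\|AB\|_{t,p}$ and $\|BA\|_{t,p}$ are at most $\|A\|_{t,\infty}\|B\|_{t,p}$.

Matrix multiplication gives
$$[A,B]_\ell(a)=\sum_{\ell_1+\ell_2=\ell}\Big\{\big(A_{\ell_1}(a+j_2)-A_{\ell_1}(a)\big)B_{\ell_2}(a)-\big(B_{\ell_2}(a+j_1)-B_{\ell_2}(a)\big)A_{\ell_1}(a)\Big\}.$$
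Write each difference as a sum of $|j_i|$ unit differences, and absorb the factor $|j_i|$ by a loss of width. We get
$$\|[A,B]\|_{s_4,2}\le C\big(\|\Delta A\|_{s_3,2}\|B\|_{s_3,\infty}+\|A\|_{s_3,\infty}\|\Delta B\|_{s_3,2}\big).\tag{5.3}$$

Cauchy's estimates give $|f|^\gamma\le C\|f\|_{L^2(\tilde\Omega)}$ for holomorphic $f$. Consequently, for holomorphic $f_a$,
$$\sum_a(|f_a|^\gamma)^2\le C\sup_{\tilde\Omega}\sum_a|f_a|^2.$$
On the supports of $P$ and $P^R$ we have $|j|\le9\langle k\rangle$ and $|\ell|\le|k|+1$. Lemmas 5 and 6 therefore yield, uniformly in $R$,
$$\begin{gathered}\|P\|_{s_2,\infty}+\|P^R\|_{s_2,\infty}\le C\epsilon,\\ \|P-P^R\|_{s_2,\infty}\le C\epsilon\rho(R),\qquad\|\Delta P^R\|_{s_2,2}\le C\epsilon\sqrt{\ln R}.\end{gathered}\tag{5.4}$$

Put $Z=\operatorname{diag}P=\sum z_a\Pi_a$. Define $S$ by $S_0=0$ and $S_\ell=-P_\ell/(k\cdot\omega+2j)$ for $\ell\neq0$, and put $G=\mathcal N(S,P,Z-P)$. By (2.2), the unitary $e^S$ conjugates $P$ to $Z+G$. Define $Z^R,S^R,G^R$ from $P^R$ in the same way.

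We have $|(k\cdot\omega+2j)^{-1}|^\gamma\le C\gamma^{-1}\langle k\rangle^{2n+3}$. So $S$ and $S^R$ satisfy (5.4) at width $s_3$, with $\epsilon/\gamma$ in place of $\epsilon$. It follows that
$$\|G\|_{s_4,\infty}\le C\epsilon,\qquad\|G-G^R\|_{s_4,\infty}\le C\epsilon\rho(R),\qquad\|G^R\|_{s_4,2}\le C\epsilon\sqrt{\ln R}.\tag{5.5}$$
The first two bounds come from (2.3). For the third, apply (5.3) to the innermost commutator in each term of $\mathcal N$, and the product inequality to the remaining commutators.

### 5.4 Conclusion

We check the hypotheses of Proposition 4 for $Z+G$. Write $\omega$-uniform column sums as $\mu_a(A)=\sum_\ell e^{s_4|\ell|}|A_\ell(a)|^\gamma$. For $a\in\mathbb N$ put
$$r_a=\min\{1,\ 2^{-a}+\epsilon^{-1}\mu_a(G)\},$$
$$t^R_a=2^{-a}+\epsilon^{-1}\big(\mu_a(G^R)+|z^R_{a+1}-z^R_a|^\gamma\big).$$
By (5.5) and self-adjointness, $|G_{ab}(k)|^\gamma\le C\epsilon e^{-s_4|k|}\min(r_a,r_b)$. Hence $\|Z\|^\gamma+|G|^\gamma_{r,s}\le C\epsilon$.

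By (5.4), (5.5) and Minkowski's inequality,
$$\sum_a(t^R_a)^2\le C\ln R,\qquad r_a\le C\rho(R)+t_a^R,\tag{5.6}$$
$$|z_a-z_b|\le\epsilon\Big(C\rho(R)+\sum_{a\le i<b}t^R_i\Big)\qquad(a\le b).\tag{5.7}$$

Let $R_K=\Lambda_1(\eta K/2)$, so that $\ln R_K=e^{\eta K/2}$. Let $E_K$ consist of the $a\in\mathbb N$ within distance $4K$ of some $i$ with $t_i^{R_K}>K^{-n-2}$. By (5.6) and Chebyshev's inequality,
$$\#E_K\le CK^{2n+5}e^{\eta K/2}\le Ce^{\eta K}.$$

If $|a-b|\le4K$ and $\{a,b\}\not\subset E_K$, then $t_i^{R_K}\le K^{-n-2}$ for all $i$ between $a$ and $b$, endpoints included. By (5.6) and (5.7), condition (b) holds with
$$\psi_K=C\big(\rho(R_K)+K^{-n-1}\big).$$
Condition (a) follows from $J(\rho)<\infty$. The weight $r$ and the sets $E_K$ depend on $V,\epsilon,\gamma$, but the constant $B$ does not.

Compose $e^{S(\epsilon V)}$, $e^S$ and the conjugation given by Proposition 4. The Sobolev bounds follow as in §4. This completes the proof of Theorem 1. ∎

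## 6. Proof of Theorem 2

### 6.1 An obstruction to reducibility

**Lemma 7.** If $\omega$ is rationally independent and (1.1) is reducible, then
$$\sup_t\|\mathcal U(t;\varphi)-\mathcal U(t;0)\|\to0\qquad\text{as }\varphi\to0.$$

*Proof.* By (1.2), $\mathcal G_t$ is uniformly bounded. For $\varphi=\omega s$,
$$\mathcal U(t;\varphi)=\mathcal U(t+s;0)\,\mathcal U(s;0)^{-1}=U(\varphi+\omega t)\,\mathcal G_t\,U(\varphi)^{-1}.$$
For fixed $t$, the first and last expressions are norm-continuous in $\varphi$. By density they agree for all $\varphi$. The claim now follows from the uniform continuity of $U^{\pm1}$. ∎

### 6.2 Resonators

**Lemma 8.** There are $j_0\ge1$ and $c_0\in(0,1)$ with the following property. For $j_0\le j\le p$ there exist real $f,g\in C_c^\infty(\frac12\sqrt p,\sqrt p)$, with $|f|,|g|\le1$ and $|f'|,|g'|\le C\sqrt p$, such that
$$\int f\,(h_{p+j}^2-h_p^2)\,dx\ge2c_0,\qquad\int g\,h_ph_{p+j}\,dx\ge2c_0 .$$

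*Proof.* Fix a nonzero $\zeta\in C_c^\infty(\frac12,1)$ with $0\le\zeta\le1$. Write $\theta=\theta_p$, $\tilde\theta=\theta_{p+j}$ and $y=x/\sqrt p$. Take
$$f=\zeta(y)\cos2\tilde\theta,\qquad g=\zeta(y)\cos(\theta+\tilde\theta).$$
Insert (F2) and change variables to $y$. The products of amplitudes, including the Jacobian, are bounded above and below and have bounded derivatives, uniformly in $j\le p$.

Expand
$$\cos2\tilde\theta\,(\cos^2\tilde\theta-\cos^2\theta)\qquad\text{and}\qquad\cos(\theta+\tilde\theta)\cos\theta\cos\tilde\theta.$$
Each equals $\frac14$ plus a linear combination of cosines of $2\theta$, $2\tilde\theta$, $4\tilde\theta$ and $2(\tilde\theta\pm\theta)$.

The phase $\tilde\theta-\theta$ has $y$-derivative comparable to $j$ and second derivative $O(j)$. The other phases have the same properties with $p$ in place of $j$. One integration by parts shows that both integrals are at least $c-C/j$, with $c>0$ absolute. ∎

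**Lemma 9.** Let $j\ge j_0$, $0<\delta\le1$ and $R\ge1$. There exist

- a shell $\Sigma=\{R<|x|<R'\}$ with $R'\ge R+1$;
- real $f,g\in C_c^\infty(\Sigma)$ with $|f|,|g|\le1$;
- a closed subspace $\mathfrak h\subset L^2$, invariant under $e^{itH_0}$, $f$ and $g$, on which $H_0$ has simple spectrum;
- normalized eigenfunctions $\phi_0,\phi_1\in\mathfrak h$ with eigenvalues $E$ and $E+4j$,

such that
$$\langle\phi_1,f\phi_1\rangle-\langle\phi_0,f\phi_0\rangle\ge c_0,\qquad\langle\phi_1,g\phi_0\rangle\ge c_0,\tag{6.1}$$
$$\|\mathbf 1_{\Sigma^c}u\|\le\delta\|(H_0-E+i)u\|\qquad(u\in\mathfrak h\cap\mathcal H^2).\tag{6.2}$$
If $d=1$, then $R'\le CRj\delta^{-3}$ and $|f'|,|g'|\le C|x|$. If $d\ge2$, then $R'\le R+Cj^2/\delta$ and $f,g$ are radial.

*Proof.* Let $C_1$ be a large constant.

*Case $d=1$.* Take $\mathfrak h=L^2$, $p=\lceil C_1Rj\delta^{-2}\rceil^2$ and $R'=C_1\sqrt p/\delta$. Let $\phi_0=h_p$ and $\phi_1=h_{p+2j}$. Lemma 8, with $2j$ in place of $j$, gives $f$, $g$ and (6.1).

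We have $\|\mathbf 1_{|x|\le R}h_a\|^2\le CR(1+a)^{-1/2}$. This follows from (F2) if $R\le\sqrt a$ and is trivial otherwise. Hence
$$\|\mathbf 1_{|x|\le R}(H_0-E+i)^{-1}\|^2_{HS}\le\sum_a\frac{CR(1+a)^{-1/2}}{1+(a-p)^2}\le\frac{CR}{\sqrt p}\le\frac{\delta^2}2 .$$
Also $\|xu\|^2\le\langle u,H_0u\rangle\le Cp\|(H_0-E+i)u\|^2$. This controls the region $|x|\ge R'$ and proves (6.2).

*Case $d\ge2$.* Write $r=|x|$. Let $\mathfrak h$ consist of the functions $r^{-(d-1)/2}v(r)Y(x/r)$, where $Y$ is a fixed real normalized spherical harmonic of degree $l$. On $\mathfrak h$, the eigenvalues of $H_0$ are $2l+d+4p$, $p\in\mathbb N$, and they are simple. On $v\in L^2(0,\infty)$, $H_0$ acts as
$$-\partial_r^2+(r-\mu/r)^2+2\mu,\qquad\mu^2=(l+\tfrac d2-1)^2-\tfrac14 .$$

Put $L=C_1j^2/\delta$ and $R'=R+2L+1$, and choose $l$ so that $\sqrt\mu\in[R+L,R+L+1]$. With $y=r-\sqrt\mu$,
$$(r-\mu/r)^2=y^2(1+\sqrt\mu/r)^2\ge y^2.\tag{6.3}$$
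For $|y|\le\sqrt\mu/2$, this potential equals $4y^2+O(|y|^3/\sqrt\mu)$.

The function $v_p(y)=2^{1/4}h_p(\sqrt2y)$ is an eigenfunction of $-\partial_y^2+4y^2$ with eigenvalue $4p+2$. For $p\ge1$ it satisfies $\|y^3v_p\|\le Cp^{3/2}$ and $\|yv_p\|+\|v_p'\|\le C\sqrt p$. Moreover,
$$2\mu+4p+2=2l+d+4p+O(1/\mu).$$
Cut $v_p$ off smoothly, on the scale $\sqrt\mu$, to $|y|\le\sqrt\mu/2$. The result is a quasimode for the eigenvalue $2l+d+4p$, with error $O(p^{3/2}/\sqrt\mu)$. The spectral gaps equal $4$. So the corresponding real eigenfunction, with a suitable sign, is within $Cp^{3/2}/\sqrt\mu$ of $v_p$ in $L^2$.

Let $\phi_0,\phi_1$ be these eigenfunctions for $p=j$ and $p=2j$. The errors are then at most $C/C_1$. The functions of Lemma 8 for $p=j$, evaluated at $\sqrt2y$, are supported in $\Sigma$ and satisfy (6.1).

Finally, (6.3) gives
$$\|yu\|^2\le\langle u,(H_0-2\mu)u\rangle\le Cj\|(H_0-E+i)u\|^2.$$
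Since $|y|\ge L$ outside $\Sigma$, (6.2) follows. ∎

### 6.3 The potential

For $K\ge1$ put $M_K=\lceil e^{2\sigma K}\rceil$. List all integer triples $(k,j,m)$ with
$$|k|=K,\qquad j_0\le j\le2K,\qquad|m|\le M_K,$$
in order of increasing $K$. Apply Lemma 9 to each triple in turn, with $\delta=1/M_K$. Start the first shell at $R=1$, and each later shell at the outer radius of the previous one.

There are at most $e^{CK}$ triples of level at most $K$. Each adds at most $e^{CK}$ to the radius if $d\ge2$, and multiplies the radius by at most $e^{CK}$ if $d=1$. So all shells of level $K$ lie in $|x|\le\Lambda_d(C_2K)$, for some constant $C_2$. Put $\rho_K=\rho(\Lambda_d(C_2K))$ and
$$V(x,\varphi)=\sum_{(k,j,m)}\frac{\rho_{|k|}}2\Big(\frac m{M_{|k|}}f_{kjm}(x)+e^{-\sigma|k|}\cos(k\cdot\varphi)\,g_{kjm}(x)\Big).$$
The shells are disjoint and locally finite. Thus $V$ is smooth and belongs to $\mathcal V(\rho,\sigma)$. It is radial if $d\ge2$, and $|\partial_xV|\le C|x|\rho(|x|)$ if $d=1$.

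### 6.4 The frequencies

Since $J(\rho)=\infty$, we have $\sum K^{n-1}\rho_K=\infty$. By Cauchy condensation, also $\sum K^{n-1}\min(\rho_K,K^{-n})=\infty$.

By (2.1) and the Borel–Cantelli lemma, for almost every $\omega$ only finitely many $k$ satisfy either of the conditions
$$\operatorname{dist}(k\cdot\omega,4\mathbb Z)<|k|^{-n-1},\qquad\min_{|j|<j_0}|k\cdot\omega-4j|\le|k|^{-n}.$$
Apply (F5) to $\omega/4$ and the functions $\frac\alpha4\min(\rho_K,K^{-n})$, for $\alpha=1,\frac12,\frac13,\dots$. Replace $(k,j)$ by $(-k,-j)$ when necessary.

We obtain a full-measure set $\Omega_*\subset\Omega$ of rationally independent frequencies with the following property. For every $\alpha\in(0,1]$ there are pairs $(k,j)$, with $K=|k|$ arbitrarily large and $j\ge j_0$, such that
$$K^{-n-1}\le|k\cdot\omega-4j|\le\alpha\min(\rho_K,K^{-n}).\tag{6.4}$$
For these pairs, automatically $j\le2K$ and $\rho_K\ge K^{-n-1}$.

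### 6.5 Failure of reducibility

Fix $\omega\in\Omega_*$ and $\epsilon>0$. Let $K\to\infty$ along solutions of (6.4) with $\alpha=\min(1,c_0\epsilon/4)$, and put $\lambda_K=\epsilon\rho_K/2$.

**The frequency shift of a resonator.** Consider any resonator from Lemma 9. On $\mathfrak h$ the eigenvalues of $H_0$ are simple, with gaps at least $2$. So there is an absolute $\lambda_0>0$ such that, for $|\lambda|\le\lambda_0$, the eigenpairs of $H_0+\lambda f$ issuing from $\phi_0,\phi_1$ are smooth in $\lambda$, with $\|\phi_i(\lambda)-\phi_i\|\le C|\lambda|$. Let $4j+e(\lambda)$ be the difference of their eigenvalues. Decreasing $\lambda_0$, (6.1) and the Feynman–Hellmann formula give
$$e(0)=0,\qquad\tfrac{c_0}2\le e'(\lambda)\le2,\qquad|\langle\phi_1(\lambda),g\phi_0(\lambda)\rangle|\ge\tfrac{c_0}2.\tag{6.5}$$

We want to tune a resonator to $k\cdot\omega$ by varying $m$. This requires the functions $e$ of the resonators $(k,j,m)$ to be nearly independent of $m$. We now refine the choices in §6.3 so that, for each $(k,j)$,
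$$|e_{kjm}(\lambda)-e_{kj0}(\lambda)|\le M_K^{-1}\qquad(|\lambda|\le\lambda_0,\ |m|\le M_K).\tag{6.6}$$
The refinement does not depend on $\omega$ or $\epsilon$.

*Case $d\ge2$.* Use $\delta=cM_K^{-1}$ in §6.3, with $c$ small. For fixed $j$, the function $f$ is the same function of $y$ in every shell. Let $v$ be a normalized eigenfunction of $-\partial_y^2+4y^2+\lambda f$ on $\mathbb R$, of index $j$ or $2j$.

Its eigenvalue is $O(j)$, so $\|v'\|^2+\|yv\|^2\le Cj$. Multiplying its equation by $y^{2i}v$ and integrating gives
$$4\|y^{i+1}v\|^2\le Cj\|y^iv\|^2+C\|y^{i-1}v\|^2\qquad(i=1,2).$$
Hence $\|y^3v\|\le Cj^{3/2}$. The quasimode argument of Lemma 9 now shows that $e_{kjm}(\lambda)$ is within $Cj^{3/2}/\sqrt\mu\le C\delta$ of the shift for this model operator. The model does not depend on $m$, so (6.6) follows.

*Case $d=1$.* The functions $e$ extend holomorphically to a fixed disc $|\lambda|<\lambda_1$ and are uniformly bounded there, because $|f|\le1$ and the gaps are at least $2$. We may assume $\lambda_0\le\lambda_1/2$. We will use this only through
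$$|e(\lambda)-e'(0)\lambda|\le C\lambda^2,\qquad e'(0)=\langle\phi_1,f\phi_1\rangle-\langle\phi_0,f\phi_0\rangle,$$
to see that a pigeonhole choice on $e'(0)$ alone would be too coarse. Instead we compare the matrices of $f$ directly.

Take $p$ even, and write $f_p$ for the function $\zeta(x/\sqrt p)\cos2\theta_{p+2j}$ of Lemma 9. Let $L\ge4j$ and $p\ge L^2$. For $|a|,|b|\le L$, insert (F2) in $(f_p)_{p+a,p+b}$. This is legitimate for large $p$, since $\operatorname{supp}\zeta$ is compact in $(\frac12,1)$.

All phases except $\theta_{p+a}+\theta_{p+b}-2\theta_{p+2j}$ have $y$-derivative comparable to $p$, and contribute $O(1/p)$. Since $\partial_a\theta_a(x)=-\arccos(x/\sqrt{2a+1})$, Taylor expansion of the remaining phase and of the amplitudes gives
$$(f_p)_{p+a,p+b}=\frac1{2\pi}\int\frac{\zeta(y)\cos\big((a+b-4j)\arccos(y/\sqrt2)\big)}{\sqrt{2-y^2}}\,dy+O(L^2/p).$$
The integral does not depend on $p$. So the compression of $H_0-E+\lambda f_p$ to the modes $p-L,\dots,p+L$ is within $CL^3/p$, in operator norm, of a matrix independent of $p$.

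Let $\Pi$ be the projection on these modes. Since $\|(H_0-E-4ji)\phi_i(\lambda)\|\le C$ for $i=0,1$, we have $\|(1-\Pi)\phi_i(\lambda)\|\le C/L$. Thus $\Pi\phi_i(\lambda)$ is a quasimode of the compression, with error $C/L$. All the operators involved have their eigenvalues within $2\lambda_0<1/2$ of the unperturbed ones, so the eigenvalues are matched unambiguously.

It follows that $e(\lambda)$ is within $C(L^{-1}+L^3/p)$ of a function depending only on $j$ and $L$. Take $L=\lceil CKM_K\rceil$ and use $\delta=1/L$ in §6.3. Then $p\ge L^4$, and (6.6) follows.

In both cases $e^{-CK}\le\delta\le1/M_K$. So §6.3 and §6.4 hold unchanged, with a larger $C_2$. From now on $V$ is built with these choices.

**Tuning.** For large $K$, (6.4) gives $|k\cdot\omega-4j|\le\frac{c_0}2\min(\lambda_K,\lambda_0)$. By (6.5), there is $\lambda_*$ with $|\lambda_*|\le\min(\lambda_K,\lambda_0)$ and $4j+e_{kj0}(\lambda_*)=k\cdot\omega$. Round $\lambda_*$ towards zero to a value $\lambda=\lambda_Km/M_K$. By (6.5) and (6.6), the resonator $(k,j,m)$ has transition frequency $\nu=4j+e_{kjm}(\lambda)$ with
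$$|\nu-k\cdot\omega|\le(1+\epsilon)/M_K.$$
From now on $f,g,\Sigma,E,\mathfrak h$ refer to this resonator. Put
$$\beta=\lambda_Ke^{-\sigma K},\qquad\vartheta=\sqrt{c_0}/4,\qquad T=\vartheta/\beta.$$
Then $T\to\infty$ and $T\le2\epsilon^{-1}K^{n+1}e^{\sigma K}$. Therefore $KT/M_K\to0$.

**The resonant transition.** Let $u_\pm(t)\in\mathfrak h$ solve the Schrödinger equation with
$$H_\pm(t)=H_0+\lambda f\pm\beta\cos(k\cdot\omega t)\,g,\qquad u_\pm(0)=\phi_0(\lambda).$$
Expand $u_\pm(T)$ in the Dyson series around $H_0+\lambda f$. The difference $u_+(T)-u_-(T)$ is twice the sum of the odd terms.

By (6.5), the component of the first-order term along $\phi_1(\lambda)$ has modulus at least
$$\frac{c_0\beta}2\Big|\int_0^Te^{i\nu t}\cos(k\cdot\omega t)\,dt\Big|=\frac{c_0\vartheta}4+o(1).$$
Here we used $T|\nu-k\cdot\omega|\to0$ and $\nu+k\cdot\omega\ge1$. The higher odd terms have total norm at most $\sinh\vartheta-\vartheta\le\vartheta^3=c_0\vartheta/16$. Hence, for large $K$,
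$$\|u_+(T)-u_-(T)\|\ge c_0\vartheta/4.\tag{6.7}$$

**The other shells.** Put $\varphi_+=0$ and $\varphi_-=\frac\pi K(\operatorname{sgn}k_i)_{i\le n}$. Then $k\cdot\varphi_-=\pi$ and $\varphi_-\to0$. The Hamiltonian $H_0+\epsilon V(x,\varphi_\pm+\omega t)$ differs from $H_\pm(t)$ by a function bounded by $\epsilon\mathbf 1_{\Sigma^c}$.

The vector $v=(H_\pm-E)u_\pm$ is a mild solution of $i\dot v=H_\pm v+i\dot H_\pm u_\pm$. So, on $[0,T]$,
$$\|v(t)\|\le C+\beta|k\cdot\omega|T\le CK.$$
It follows that $\|(H_0-E+i)u_\pm(t)\|\le CK$. By Duhamel's formula and (6.2),
$$\|\mathcal U(T;\varphi_\pm)\phi_0(\lambda)-u_\pm(T)\|\le C\epsilon KT/M_K\to0 .$$
Together with (6.7), this gives
$$\liminf\|\mathcal U(T;\varphi_-)-\mathcal U(T;0)\|\ge c_0\vartheta/4,$$
although $\varphi_-\to0$. By Lemma 7, equation (1.1) is not reducible. ∎

## References

[BBHM] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, arXiv:1708.01517.

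[BDM] R. Bhatia, C. Davis, A. McIntosh, *Perturbation of spectral subspaces and solution of linear operator equations*, Linear Algebra Appl. 52/53 (1983), 45–67.

[BLM] D. Bambusi, B. Langella, R. Montalto, *Reducibility of non-resonant transport equation on $\mathbb T^d$ with unbounded perturbations*, Ann. Henri Poincaré 20 (2019), 1893–1929.

[F] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[GP] B. Grébert, E. Paturel, *On reducibility of quantum harmonic oscillator on $\mathbb R^d$ with quasiperiodic in time potential*, Ann. Fac. Sci. Toulouse Math. 28 (2019), 977–1014.

[GT] B. Grébert, L. Thomann, *KAM for the quantum harmonic oscillator*, Comm. Math. Phys. 307 (2011), 383–427.

[HW] E. Haus, Zhiqiang Wang, *On the reducibility of the 1d quantum harmonic oscillator with a quasi-periodic bounded potential*, arXiv:2509.01484.

[HY] X. Hou, J. You, *Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems*, Invent. Math. 190 (2012), 209–260.

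[LW1] Z. Liang, Zhiqiang Wang, *Reducibility of quantum harmonic oscillator on $\mathbb R^d$ perturbed by a quasi-periodic potential with logarithmic decay*, arXiv:2111.11678.

[LW2] Z. Liang, Zhiqiang Wang, *Reducibility of 1-D quantum harmonic oscillator with decaying conditions on the derivative of perturbation potentials*, arXiv:2111.11679.

[Sp] V. G. Sprindžuk, *Metric Theory of Diophantine Approximations*, Winston/Wiley, 1979.

[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.

[W] W.-M. Wang, *Pure point spectrum of the Floquet Hamiltonian for the quantum harmonic oscillator under time quasi-periodic perturbations*, Comm. Math. Phys. 277 (2008), 459–496.

[WL] Zhiguo Wang, Z. Liang, *Reducibility of 1D quantum harmonic oscillator perturbed by a quasiperiodic potential with logarithmic decay*, Nonlinearity 30 (2017), 1405–1448.
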